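\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{fact}{Fact}
\theoremstyle{definition}
\newtheorem{defn}{Definition}
\newcommand{\PM}{\mathrm{PerfMatch}}
\newcommand{\Sig}{\mathrm{Sig}}
\newcommand{\Pf}{\mathrm{Pf}}
\newcommand{\bg}{\mathrm{big}}
\newcommand{\cl}{\mathrm{cl}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\FF}{\mathbb{F}}
\title{Counting perfect matchings in graphs that exclude a fan grid}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The \emph{fan grid} $F_{k,t}$ is a grid with $k$ extra vertices, each adjacent to its own stretch of the second row. The \emph{fan number} of a minor-closed class is the largest $k$ such that the class contains $F_{k,t}$ for all $t$. It is finite exactly on the polynomial side of the dichotomy for counting perfect matchings (Thilikos and Wiederrecht 2022). For every class of fan number $k$, we count perfect matchings with $\OO(n^{\max\{k,\omega/2\}})$ arithmetic operations, and we show that exponent $\Omega(k/\log k)$ is necessary under ETH.

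The algorithm takes time $\OO(n^{\omega/2})$ if a single-crossing graph or $K_6$ is excluded, $\OO(n^2)$ if $K_7$ is excluded, and $\OO(n^k)$ on $k$-apex graphs with $k\ge2$. The first exponent is known to be optimal already for planar graphs. We prove that the other two are optimal under SETH.
\end{abstract}

\section{Introduction}

For an $n$-vertex graph $G$ with edge weights $w$ from a field $\FF$, let $\PM(G)$ be the sum of $\prod_{e\in M}w(e)$ over all perfect matchings $M$. With unit weights, this is the number of perfect matchings. It is the partition function of the dimer model, it includes the permanent, and computing it is $\mathsf{\#P}$-hard \cite{Val79}. In upper bounds, we charge unit time for a field operation. We fix $\omega\in(2,3]$ such that $m\times m$ matrices can be multiplied in time $\OO(m^\omega)$, for instance $\omega=2.372$.

On planar graphs, $\PM$ reduces to a Pfaffian \cite{Kas,TF} and can be evaluated in time $\tilde\OO(n^{\omega/2})$ \cite{LRT,Yus}. Curticapean and Wang \cite{CW} showed that algebraic circuits cannot beat half the matrix multiplication exponent here. Polynomial algorithms were also found for bounded genus \cite{GL,Tes} and for graphs without a $K_{3,3}$ minor \cite{Lit,Vaz} or a $K_5$ minor \cite{STW}. Curticapean \cite{C14} obtained time $\OO(n^4)$ whenever the excluded minor is \emph{single-crossing}, that is, has a plane drawing with at most one crossing. A parallel algorithm for this case is given in \cite{EV}.

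A graph is \emph{$k$-apex} if deleting at most $k$ vertices makes it planar. Brute force handles such graphs in time $n^{k+\OO(1)}$. Curticapean and Xia ruled out time $n^{o(k/\log k)}$ under the counting version of the exponential-time hypothesis ETH \cite{CX15}, and they proved $\mathsf{\#P}$-hardness for $K_8$-minor-free graphs \cite{CX22}. Thilikos and Wiederrecht \cite{TW} then classified all minor-closed classes: the problem is polynomial if the class excludes some \emph{shallow vortex grid}, and $\mathsf{\#P}$-hard otherwise. Their exponent depends on the number of apices in their structure theorem, which they bound by $2^{\mathrm{poly}(h)}$ for an excluded minor on $h$ vertices. They remark that this dependence might be improvable.

We identify a parameter that governs the exponent. For $k\ge1$ and $t\ge2$, take a grid with $t$ rows and $kt$ columns, and divide the columns into $k$ blocks of $t$ consecutive ones. The \emph{fan grid} $F_{k,t}$ has $k$ further vertices $x_1,\dots,x_k$, where $x_i$ is adjacent to the vertices of the \emph{second} row in block $i$. The \emph{fan number} of a minor-closed class is the supremum of all $k$ such that the class contains $F_{k,t}$ for every $t$. It is $0$ if there is no such $k$. By Fact~\ref{fact:fan} below, it is finite if and only if the class excludes a shallow vortex grid.

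\begin{thm}\label{thm:main}
Let $\GG$ be a minor-closed class of finite fan number $k$, and let $\FF$ have characteristic other than $2$. Then $\PM(G)$ can be computed deterministically in time $\OO(n^{\max\{k,\omega/2\}})$ for $G\in\GG$.
\end{thm}

\begin{thm}\label{thm:lower}
The following bounds hold for counting perfect matchings in unweighted graphs.
\begin{enumerate}
\item[(a)] Assume the strong exponential-time hypothesis SETH, and let $k\ge2$ and $\varepsilon>0$. There is no $\OO(n^{k-\varepsilon})$ time algorithm for $k$-apex graphs, even for counting modulo a given odd prime $p\le(\log n)^2$.
\item[(b)] Assume ETH. There is $\delta>0$ such that no minor-closed class of finite fan number $k\ge2$ admits an $\OO(n^{\delta k/\log k})$ time algorithm.
\end{enumerate}
\end{thm}

Thus the fan number determines the exponent of every tractable minor-closed class up to a logarithmic factor. For the most studied classes, we obtain the exact exponent:
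\begin{center}
\begin{tabular}{lcccl}
class & fan number & previously & Theorem~\ref{thm:main} & optimality\\\hline
no $H$ minor, $H$ single-crossing & $0$ & $\OO(n^4)$ & $\OO(n^{\omega/2})$ & \cite{CW}, $H$ non-planar\\
no $K_6$ minor & $1$ & $n^{\OO(1)}$ & $\OO(n^{\omega/2})$ & \cite{CW}\\
no $K_7$ minor & $2$ & $n^{\OO(1)}$ & $\OO(n^2)$ & Theorem~\ref{thm:lower}(a)\\
$k$-apex, $k\ge2$ & $k$ & $\tilde\OO(n^{k+\omega/2})$ & $\OO(n^k)$ & Theorem~\ref{thm:lower}(a)
\end{tabular}
\end{center}
For the third row, note that $2$-apex graphs have no $K_7$ minor. Arithmetic modulo the primes in Theorem~\ref{thm:lower}(a) is cheap, so for modular counting the last two rows are also tight in bit complexity.

Our algorithm rests on a refinement of the structure theorem in \cite{TW}: after deleting at most $k$ apices, all other apices can be \emph{identified into one vertex} while the genus stays bounded, up to separations of order three. The identified vertices then cost only a constant factor. This extends the known tractability of apices or monomers attached to few faces \cite{C16,GJL}. The distinction between two kinds of apices resembles the major apices of Dvo\v{r}\'ak and Thomas \cite{DT}, and the alternative between few faces and a rooted minor resembles a theorem of B\"ohme and Mohar \cite{BM}. The $n^k$ positions of the deleted apices are handled by one shared nested dissection. As in \cite{C14}, parts with three attachments are replaced by matchgates \cite{Val08}.

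Hajiaghayi and JafariRaviz \cite{HJ} recently computed the Robertson--Seymour decomposition in almost-linear time. That decomposition has vortices and does not control the apices as we require, so we construct ours directly. Our use of a central bag of a lean decomposition, and the step that restores balance in Theorem~\ref{thm:dec}, also appear in their work.

Section~\ref{sec:prep} develops the structural and algebraic tools. Sections~\ref{sec:main} and~\ref{sec:lower} prove the two theorems.

\section{Mise en place}\label{sec:prep}

Input graphs are simple. Graphs from a proper minor-closed class have $\OO(n)$ edges. We write $N(C)$ for the set of neighbors of $C$ outside $C$.

\emph{Genus} means Euler genus. Graphs of bounded genus exclude some $K_{3,m}$ as a minor. Adding an edge or identifying two vertices raises the genus by at most $2$. Replacing a vertex of degree at most $3$ by a clique on its neighbors does not raise it. For a cellularly embedded graph $T$, the graph $T^+$ has an extra vertex in every face, joined to all corners of that face.

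\subsection{Graph minors and decompositions}

The \emph{shallow vortex grid} of order $m$ is the cylindrical grid with $m$ cycles of length $4m$, where the first cycle is divided into consecutive quadruples $p_j,q_j,r_j,s_j$ and receives the chords $p_jr_j$ and $q_js_j$.

\begin{fact}\label{fact:fan}
(a) Let $P$ be drawn without crossings in a half-plane, with some \emph{terminals} on the boundary line. Choose two families of intervals of the line, each pairwise disjoint, the first of size $k$. For each interval, add a vertex adjacent to some terminals in it. The result is a minor of some $F_{k,t}$.

(b) Every shallow vortex grid is a minor of a fan grid, and conversely.
\end{fact}
\begin{proof}
(a) The graph $P$ has a model in a large grid in which the terminals reach the top row in their given order and in prescribed blocks. Use the rows $2,\dots,t$ of $F_{k,t}$ as this grid. Represent the first family by $x_1,\dots,x_k$, and the second by segments of row $1$.

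(b) The first claim follows from (a), with one interval from each family per pair of chords. For the converse, join $s_j$ to $p_{j+1}$ on the first cycle, and $r_j$ to $q_{j+1}$ through the second cycle. With the chords, this gives two disjoint paths that take turns in visiting the second cycle, so they send edges to the third cycle alternately. One path becomes row $1$. The other is cut into $k$ segments, which become $x_1,\dots,x_k$. The cycles from the third onwards give the other rows.
\end{proof}

Part (a) yields the fan numbers in the table. A single-crossing graph is a minor of some $F_{1,t}$: draw it with the crossing on the outside. Doubling $j\le3$ outer vertices of a plane $K_4$ shows that $K_{4+j}$ is a minor of some $F_{j,t}$. On the other hand, $F_{j,t}$ is $j$-apex and hence has no $K_{5+j}$ minor. For large $t$, it has $j$ disjoint non-planar subgraphs and is not $(j-1)$-apex.

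\begin{defn}
Let $R\subseteq V(H)$. The \emph{torso} of $R$ is obtained from $H[R]$ by turning the neighborhood of each component of $H-R$ into a clique. If all these neighborhoods have size at most $3$, the \emph{skeleton} of $R$ is obtained from $H[R]$ by adding, for each distinct such neighborhood $K$, one vertex adjacent to $K$. The skeleton is a minor of $H$, with one component as the branch set of each added vertex.

For disjoint $B,L\subseteq V(G)$, the graph $(G-B)/L$ arises by deleting $B$ and identifying $L$ into one vertex $*$, which is isolated if $L=\emptyset$. A \emph{$(k,d)$-nice decomposition} of $G$ is a triple $(B,L,R)$ such that:
\begin{enumerate}
\item $|B|\le k$, $|L|\le d$, and $R$ is a vertex set of $H=(G-B)/L$ containing $*$;
\item every component of $H-R$, called a \emph{piece}, has at most three neighbors in $H$;
\item the skeleton of $R$ is given with an embedding of genus at most $d$.
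\end{enumerate}
\end{defn}

\begin{thm}\label{thm:dec}
For every minor-closed class $\GG$ of finite fan number $k$, there is a constant $d$ with the following property. Given $G\in\GG$ and $Q\subseteq V(G)$, we can find in time $\OO(n\log n)$ a $(k,d)$-nice decomposition in which each piece contains at most $|Q|/2$ vertices of $Q$.
\end{thm}

The proof occupies the next two subsections. It uses the following black boxes.
\begin{enumerate}
\item[(B1)] If a minor-closed class excludes a shallow vortex grid, then for some $\alpha$ its graphs have tree-decompositions of adhesion at most $\alpha$ in which every torso has genus at most $\alpha$ after deleting at most $\alpha$ vertices \cite{TW}. We only use existence.
\item[(B2)] For fixed $q$, one can compute in linear time a \emph{$q$-lean} tree-decomposition \cite{Kor}. Its adhesion is less than $q$. For every bag and every separation of order $p<q$, one side, including the separator, contains at most $p$ vertices of the bag.
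\item[(B3)] For a fixed surface, one can find in linear time an embedding of a given graph, or a non-embeddable subgraph with a bounded number of vertices of degree at least $3$ \cite{Moh}. In an embedded graph, one can find in linear time a non-separating cycle of length at most $3$, if there is one \cite{CCL}.
\item[(B4)] For fixed $p$ and given vertex sets $I,W$, one can list in linear time at most $4^p$ \emph{important} $I$--$W$ separators of size at most $p$. For every $I$--$W$ separator $Y$ with $|Y|\le p$, there is a listed $Y'$ such that all vertices reachable from $I$ in $G-Y$ are reachable from $I$ in $G-Y'$ \cite{Marx06}, \cite[Chapter 8]{Book}. Separators may meet $I\cup W$.
\item[(B5)] If a graph has no disjoint $a$--$c$ and $b$--$z$ paths, then some set containing $a,b,c,z$ has a skeleton that can be drawn in a disc with $a,b,c,z$ on the boundary in this order \cite{Sey,Tho}. The existence of the paths can be tested in time $\OO((n+m)\log n)$ on graphs with $m$ edges \cite{Tholey}.
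\item[(B6)] For every $\gamma$, the following holds for each tangle of sufficiently large order. Let $I$ be a set of at most $\gamma$ vertices that is not contained in the small side of a separation of order less than $|I|$. Then there is a model of the $\gamma\times\gamma$ grid in which each of the first $|I|$ branch sets of the first row contains a vertex of $I$ \cite{MSW}.
\end{enumerate}

\subsection{Finding the apices}

Fix $t$ with $F_{k+1,t}\notin\GG$. By Fact~\ref{fact:fan}, (B1) applies with some $\alpha$. Let $\theta$ be a constant that is chosen last. Until the final step in the proof of Theorem~\ref{thm:dec}, \emph{bounded} means bounded independently of $G$ and $\theta$, and we take $\theta$ much larger than all bounded quantities.

Compute a $\theta$-lean decomposition of $G$, and a bag $\beta$ such that each component of $G-\beta$ contains at most half of $Q$. If $|\beta|\le\theta^2$, then $(\emptyset,\beta,\{*\})$ proves Theorem~\ref{thm:dec}. So assume $|\beta|>\theta^2$.

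A vertex set is \emph{small} if it has fewer than $\theta$ vertices in $\beta$. For $|Y|<\theta$, one component $\bg(Y)$ of $G-Y$ contains all but at most $|Y|$ vertices of $\beta$, since otherwise the components could be grouped into a separation violating (B2). We say that $Y$ \emph{cuts off} a set $X$ if $X\cap\bg(Y)=\emptyset$. This relation is monotone in $Y$. It is also transitive: if $Y'$ cuts off $Y$, then $\bg(Y')\subseteq\bg(Y)$.

\begin{lem}\label{lem:closure}
Let $p$ be bounded and $|I|\le p$. In linear time we can compute a set $\cl_p(I)\supseteq I$, of size bounded in terms of $p$, with the following property. Suppose that $Y$ cuts off $I$ and $|Y|\le p$. Then $\cl_p(I)$ cuts off every $y\in Y$ that is reached from $I$ by a path meeting $Y$ only in $y$.
\end{lem}
\begin{proof}
Choose disjoint sets $W_0,\dots,W_p\subseteq\beta$ of size $p+1$. Let $\cl_p(I)$ be the union of $I$ and all important $I$--$W_j$ separators of size at most $p$. Given $Y$, some $W_j$ lies in $\bg(Y)$, so $Y$ separates $I$ from $W_j$. Take $Y'$ as in (B4). Then $y\in Y'$, or $y$ is reachable from $I$ in $G-Y'$. As $\bg(Y')$ meets $W_j$, it contains no such vertex.
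\end{proof}

Below, $H$ is one of the graphs $G-A$, $G[\bg(A)]$ or $(G-B)/L$, where $A,B,L$ have bounded size. After deleting a bounded set from $H$, exactly one component is not small, and the union of the others is small.

Call $R\subseteq V(H)$ \emph{central} if all components of $H-R$ are small. A central set is a \emph{core} if each component has at most three neighbors, and it is \emph{tight} if its torso is $4$-connected. For example, $V(H)$ is a core.

\begin{lem}\label{lem:tight}
Let $R_0$ be central in $H$, and let each component of $H-R_0$ have a bounded number of neighbors. The following can be found in linear time.
\begin{enumerate}
\item[(a)] A tight set $R\subseteq R_0$ whose torso has no larger genus than that of $R_0$. If $R_0$ is a core, so is $R$.
\item[(b)] If $H=G-A_0$ and the torso of $R_0$ has bounded genus $h$: a set $A\supseteq A_0$ with $|A|\le|A_0|+3h$, and a tight core of $G-A$ whose torso is embedded with genus at most $h$ so that every face is bounded by a cycle and every triangle bounds a face. Its skeleton then also has genus at most $h$.
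\end{enumerate}
\end{lem}
\begin{proof}
(a) Compute a $4$-lean decomposition of the torso $T_0$ of $R_0$. Assign each component of $H-R_0$ to a bag containing its neighborhood. Every tree edge now defines a separation of $H$. Direct it to the side that is not small, and let $R$ be the bag of a sink.

A component of $H-R$ is a component of $H-R_0$, or it lies behind a tree edge. In the latter case it is small and has at most three neighbors. The torso of $R$ arises from $T_0$ by contracting each component of $T_0-R$ and replacing the resulting vertex by a clique, so the genus does not grow. A separator of size at most $3$ in this torso would extend to a separation of $T_0$ violating (B2).

(b) Apply (a), embed the torso $T$ with minimum genus, and search $T^+$ for a non-separating cycle of length at most $3$. If there is one, move its vertices in $T$ to $A$ and repeat. Cutting the surface along the cycle shows that the genus has dropped, so this happens at most $h$ times.

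At the end, every such cycle separates the surface, and by $4$-connectivity one side contains no vertex of $T$. Hence no face meets a vertex twice, and every triangle bounds a face. It follows that $T$ contains no $K_4$, whose four triangles would cover the surface. So we have a core.
\end{proof}

The next lemma compares a computed core with an unknown one.

\begin{lem}\label{lem:compare}
Let $R$ be a tight core of $H$ with skeleton $\Gamma$. Let $A'$ have bounded size, and let $R^*$ be a core of $H-A'$ whose skeleton has genus at most $g$. Call a component of $H-A'-R^*$ \emph{dirty} if it has a neighbor in $A'$. Then every subgraph $K\subseteq\Gamma$ of genus greater than $g+2|A'|$ has a vertex of degree at least $3$ whose branch set meets $A'$ or lies in a dirty component.

In particular, for $A'=\emptyset$, a tight core minimizes the genus of the skeleton among all cores.
\end{lem}
\begin{proof}
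Suppose that $K$ has no such vertex. Delete from $K$ the vertices whose branch sets meet $A'$. They have degree at most $2$, so the remaining graph $K'$ has genus greater than $g$.

The embedding of the skeleton of $R^*$ gives a drawing of $H-A'$ with all crossings confined to discs. The disc for a neighborhood $J$ contains the components with that neighborhood, and it meets the rest of the drawing only in the at most three vertices of $J$ on its boundary. Any two of these are consecutive on the boundary, so such a drawing survives contractions as well as deletions. We obtain one for $K'$. For a contradiction, it suffices to redraw each disc without crossings.

Fix $J$, and let $C$ be the union of the components with neighborhood $J$ that are not dirty. Then $C$ is small and $N_H(C)\subseteq J$. Let $Y$ be the set of vertices of $\Gamma$ whose branch sets meet $J$. Let $\Gamma_1\subseteq\Gamma$ consist of $Y$ and all edges represented by edges of $H$ with an end in $C$. It meets the rest of $\Gamma$ only in $Y$. We claim that $\Gamma_1$ can be drawn in a disc with $Y$ on the boundary.

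Put $R_1=R\cap V(\Gamma_1)$, and let $j$ be the number of vertices in $Y\setminus R$ with at least two edges in $\Gamma_1$. Define $Y'\subseteq R$ to consist of
\begin{itemize}
\item the vertices of $Y\cap R$;
\item for each vertex of $Y\setminus R$ with exactly one edge in $\Gamma_1$, the other end of that edge;
\item for each of the $j$ vertices above, its neighbor outside $R_1$, if it has one.
\end{itemize}
Then $|Y'|\le3$, and $Y'$ separates $R_1\setminus Y'$ from $R\setminus(R_1\cup Y')$ in the torso. The latter set is non-empty. Otherwise $R\subseteq C\cup Y'$, and every component of $H-(J\cup Y')$ would lie in $C$ or avoid $R$, and so be small. By $4$-connectivity, $R_1\subseteq Y'$, and hence $|R_1|\le3-j$.

Add to $\Gamma_1$ a vertex $o$ adjacent to $Y$. The only vertices that can have degree at least $3$ are $o$, the vertices of $R_1$, the $j$ vertices above, and one vertex with neighborhood $R_1$. These are at most five, and $o$ has degree at most $3$. By Kuratowski's theorem the graph is planar, which proves the claim.

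The vertices of $K'$ inside dirty components have degree at most $2$. They form paths and cycles that can be added along the boundary of the disc.
\end{proof}

\begin{lem}\label{lem:apices}
In linear time, we can find a bounded set $A$ and a tight core $R$ of $G-A$ whose torso has an embedding of bounded genus as in Lemma~\ref{lem:tight}(b).
\end{lem}
\begin{proof}
Direct each edge of the decomposition in (B1) to the side that is not small. The bag of a sink is central. By Lemma~\ref{lem:tight}(b), there is a set $A^*$ of at most $4\alpha$ vertices such that $G-A^*$ has a core $R^*$ with a skeleton of genus at most $\alpha$.

The algorithm starts with $A=\emptyset$. It computes a tight core of $H=G[\bg(A)]$ and tries to embed its skeleton in the non-orientable surface of genus $9\alpha+1$. On success, the torso has bounded genus, and Lemma~\ref{lem:tight}(b) finishes the proof. Otherwise (B3) returns a subgraph $K$ of genus greater than $9\alpha$. For each vertex of degree at least $3$ in $K$, pick a vertex $u$ of its branch set. Add all sets $\cl_p(\{u\})$ with $p=|A|+4\alpha+3$ to $A$, and repeat.

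We show that every failed round shrinks $A'=A^*\cap\bg(A)$, so at most $4\alpha$ rounds fail. Apply Lemma~\ref{lem:compare} to $A'$ and $R^*\cap\bg(A)$. For some picked vertex $u$ and some $x\in A'$, either $u=x$, or $u$ lies in a small connected set $C$ with $|N_G(C)|\le p$ and $x\in C\cup N_G(C)$. In the second case, $\cl_p(\{u\})$ cuts off $N_G(C)$ by Lemma~\ref{lem:closure}, and hence also $C$. In both cases, $x$ leaves $\bg(A)$.
\end{proof}

\subsection{Identifying all but $k$ apices}

Fix $A$ and $R$ from Lemma~\ref{lem:apices}. Let $T$ be the torso, embedded in a surface $\Sigma$ of bounded genus $h$. A \emph{flap} is a component of $G-A-R$. From now on, we say that $Y\subseteq R$ cuts off a set if $A\cup Y$ does. For $|Y|<\theta-|A|$, the set $\bg(A\cup Y)\cap R$ is a component of $T-Y$. These components define a tangle of order $\lfloor(\theta-|A|)/3\rfloor$ in $T$, because any three of them with $|Y|$ below this order intersect.

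Let $Z\subseteq R$ be bounded and non-empty. A face is \emph{special} if it has a vertex in $Z$. A vertex $v\in R$ is \emph{weak} if it is cut off by $Z\cup Y$ for some $Y\subseteq R\setminus\{v\}$ with $|Y|\le2$, and \emph{strong} otherwise. The strong vertices are those of the $3$-connected component of $T-Z$ to which the tangle points, so they can be found in linear time \cite{HT}. The weak vertices outside $Z$ induce \emph{weak components}. Each of these has at most two strong neighbors and is cut off by them together with $Z$. Since $T$ is $4$-connected, it also has a neighbor in $Z$.

For $B\subseteq A$, a \emph{root} is a vertex of $G-A$ with a neighbor in $A\setminus B$. A flap is \emph{rooted} if it contains a root. We record the positions of roots in $T$ by three kinds of \emph{sites} of $B$, each with a set of faces.
\begin{itemize}
\item A \emph{vertex site} is a vertex $v\in R$ that is a root, or is adjacent to a rooted flap with at most two neighbors. Its faces are all faces at $v$.
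\item An \emph{edge site} is the neighborhood $\{a,b\}$ of a rooted flap. Its faces are the two faces at $ab$.
\item A \emph{triangle site} is the neighborhood $K=\{a,b,c\}$ of a rooted flap. Its side $ac$ is \emph{closed} if $G-A$ has two disjoint paths without inner vertices in $R$, one from $a$ to $c$, and one from $b$ to a root in a flap with neighborhood $K$. Otherwise the side is \emph{open}. The faces of the site are the face bounded by $K$ and the faces across its open sides.
\end{itemize}
If $ac$ is open, then $ac\notin E(G)$ and only one flap is adjacent to both $a$ and $c$. So (B5) finds all open sides in time $\OO(n\log n)$.

A site is \emph{settled} by $Z$ if it has a weak vertex or a special face. An edge site $\{a,b\}$ is also settled if one of its faces has no strong vertex besides $a$ and $b$. Settled sites remain settled when $Z$ grows.

\begin{lem}\label{lem:settled}
If $Z$ settles all sites of $B$, and $L=(A\setminus B)\cup Z$, then $(G-B)/L$ has a core whose skeleton has genus at most $h+2|Z|$.
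\end{lem}
\begin{proof}
Start with the set consisting of $*$ and the strong vertices. The components outside it are of two types: a weak component together with its adjacent flaps, or a flap whose neighbors are strong or in $Z$. All of them are small. We draw the skeleton in $\Sigma$, allowing any vertex of $Z$ to stand for $*$. Identifying $Z$ afterwards costs genus at most $2|Z|$.

Take $T$, and put a vertex of degree $3$ into each triangular face that is the neighborhood of a flap. Triangulate every other special face by chords from one of its vertices in $Z$. Now each strong vertex site is adjacent to $Z$. Contract each weak component, with the adjacent added vertices, to one vertex. This vertex is adjacent to $Z$ and to the strong neighbors of the component, so it represents the component of the first type. Components with at most two neighbors can be drawn beside existing edges. Only edge and triangle sites with all vertices strong still need a connection to $*$.

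If an edge site $\{a,b\}$ has a special face, then $ab$ lies on a triangle $abz$ with $z\in Z$ inside that face. Put a vertex of degree $3$ there, unless there is one already. If it has no special face, then $a$ and $b$ are adjacent to a common weak component, whose vertex already represents the neighborhood $\{a,b,*\}$.

A triangle site $\{a,b,c\}$ has an open side $ac$ on a special face, and hence on a triangle $acz$ with $z\in Z$. Its flap $D$ is the only source of the edge $ac$ in $T$, so $acz$ is empty. Remove $ac$ and the vertex representing $D$. This leaves an empty quadrilateral $abcz$. In the graph formed by the edges of $(G-B)/L$ incident with $D$, there are no disjoint $a$--$c$ and $b$--$*$ paths. Add the set given by (B5) to the core, and draw its skeleton in the quadrilateral.
\end{proof}

\begin{lem}\label{lem:edges}
If $Z$ settles all vertex sites of $B$, then in linear time we can find a bounded set $Z'\supseteq Z$ that settles all edge sites of $B$.
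\end{lem}
\begin{proof}
Start with $Z'=Z$. While some edge site $\{a,b\}$ is not settled by $Z'$, add $a$ and $b$ to $Z'$. When the site is chosen, $a$ and $b$ are strong vertex sites, so they lie on faces $f,f'$ containing vertices $z,z'\in Z$. Regard the walk $zfabf'z'$ in $T^+$ as a chain modulo $2$. We show that these chains are independent in $H_1(\Sigma,Z;\mathbb Z_2)$. This bounds the number of rounds by $h+|Z|$.

Otherwise, the sum of some chosen chain and earlier chains is the boundary of a set $\Delta$ of triangles of $T^+$. Let $\{a,b\}$ be its site, and consider $Z'$ just before this site is chosen. The boundary contains the edge $ab$, and all its vertices in $T$ belong to $Z'\cup\{a,b\}$. So each component of $T-Z'-\{a,b\}$ lies inside or outside $\Delta$. After complementing $\Delta$ if necessary, the component that is not cut off lies outside.

One face $f_0$ at $ab$ has its triangle $f_0ab$ in $\Delta$. This face is not special for $Z'$, so its vertex in $T^+$ is on none of the chains, and all of $f_0$ lies in $\Delta$. Hence the other vertices of $f_0$ are cut off by $Z'\cup\{a,b\}$. They are weak, so the site was settled, a contradiction.
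\end{proof}

The following lemma is the only place where the value of the fan number matters.

\begin{lem}\label{lem:fan}
In time $\OO(n\log n)$, we can find $B\subseteq A$ with $|B|\le k$ and a bounded set $Z$ that settles all vertex and triangle sites of $B$.
\end{lem}
\begin{proof}
Call the subsets $B\subseteq A$ with $|B|\le k$ \emph{colors}. We select unsettled sites greedily, and show that selecting $M$ sites of every color yields an $F_{k+1,t}$ minor when $M$ is a large enough bounded number. Below, \emph{many} means a number that tends to infinity with $M$.

We repeatedly use \emph{thinning}. Suppose that each color has $m$ items and that $\OO(m)$ pairs of items are in conflict. A random choice of $s$ items per color contains $\OO(s^2/m)$ conflicts in expectation. So if there are many items of each color, we can keep many of each color without any conflict.

\medskip\noindent\textbf{(i) Selecting sites.}
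Start with $I=\emptyset$ and with one arbitrary vertex in $Z$. Go through the colors cyclically, $M$ times each. If $Z$ settles all vertex and triangle sites of the current color, stop and return it. Otherwise select an unsettled such site $o$. Let $D(o)$ be the set of vertices on its faces, and note that $D(o)\cap Z=\emptyset$.

Choose three \emph{terminals} in $D(o)$ that cannot all be cut off by $Z$ and two further vertices. For a triangle site, take its three vertices, which are strong. For a vertex site $v$, three edges at $v$ in the $3$-connected component give three paths in $T-Z$ from $v$ to strong vertices, disjoint except at $v$. Take their second vertices. Add the terminals to $I$. Then add the following to $Z$:
\begin{itemize}
\item the vertices of $o$;
\item one vertex of each non-empty set $D(o)\cap D(o')$, where $o'$ was selected earlier;
\item the set $\cl_p(I)\setminus A$ for $p=|A|+|I|+2$, with each vertex in a flap replaced by the neighbors of that flap in $R$.
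\end{itemize}
The size of $Z$ is bounded in terms of $M$ and $|A|$, and the running time is as claimed. Suppose from now on that the procedure never stops early.

We claim that $I$ is \emph{free}, meaning that no set of fewer than $|I|$ vertices of $R$ cuts it off. Assume this before a new triple $J$ is added, and suppose that $Y$ cuts off $I\cup J$ with $|Y|\le|I|+2$. Let $Y_1$ consist of all $y\in Y$ reached from $I$ by a path in $G-A$ that meets $Y$ only in $y$. Then $Y_1$ cuts off $I$, so $|Y\setminus Y_1|\le2$. By Lemma~\ref{lem:closure}, applied to $A\cup Y$, the set $Z$ cuts off $Y_1$. Thus $Z\cup(Y\setminus Y_1)$ cuts off $Y$, and hence $J$. This contradicts the choice of $J$. Note that subsets of free sets are free.

Let $O(o)\subseteq V(T^+)$ consist of the vertices of $o$ and its face vertices. Extend this connected set by the vertices chosen from the sets $D(o)\cap D(o')$ when $o$ was selected. The extended sets are connected, and they are pairwise disjoint because $D(o)$ avoided $Z$ at that time. Two of them are adjacent whenever the corresponding sets $D(o)$ meet. Contracting them gives a graph of genus at most $h$, so there are only $\OO(M)$ such pairs. After thinning, the sets $D(o)$ are pairwise disjoint.

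\medskip\noindent\textbf{(ii) Linking the sites to a grid.}
Apply (B6) in $T$ to the remaining terminals, with $\gamma$ large compared to their number and to $t$. Discard the sites with a terminal in the first four columns.

Each $D(o)$ meets only $\OO(h+1)$ rows within the columns $5,\dots,\gamma-4$. To see this, note that $O(o)$ has at most three vertices in $T$, so it avoids one of the first four and one of the last four columns. If $D(o)$ met $m+3$ rows, then these two columns, $O(o)$, and segments of $m$ rows would form a $K_{3,m}$ minor of $T^+$.

Hence some $t+1$ consecutive rows below the first, restricted to the columns $5,\dots,\gamma-4$, avoid all sets $D(o)$. Call this subgrid the \emph{band}, and number its rows $0,\dots,t$. From each terminal, take a path down its column to a first vertex in row $0$ of the band. Call this path a \emph{leg}.

Two sites $o\ne o'$ are in conflict if $D(o)$ meets a leg of $o'$. The number of conflicts is linear in the number of sites. Indeed, the vertices of each site cause at most three conflicts. Deleting the vertices of all sites splits the legs into linearly many paths, and all other conflicts are adjacencies in $T^+$ between these paths and the sets $O(o)$. After thinning, there are no conflicts.

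For a vertex site $v$, let all three legs start at $v$: shorten a leg that contains $v$, and extend the others by one edge.

\medskip\noindent\textbf{(iii) Arches.}
Let the legs of a site be $P_a,P_b,P_c$, ending in columns $\lambda<\mu<\rho$. For a triangle site, let $a,b,c$ be their first vertices. An \emph{arch} is a path in $P_a\cup P_c\cup T[D(o)]$ that joins the last vertices of $P_a$ and $P_c$ and avoids $P_b$.

If $o$ is a triangle site with $ac$ closed, take the arch formed by $P_a$, $ac$ and $P_c$. In the other cases, we define a walk $W$ from $P_a$ to $P_c$. For a triangle site, $W$ is the boundary of the face across $ac$, without the edge $ac$. For a vertex site $v$, take the faces at $v$ between $P_a$ and $P_c$ on the side not containing $P_b$, and let $W$ run along their boundaries without $v$. If $W$ avoids $P_b$, we obtain an arch in $P_a\cup W\cup P_c$.

Otherwise call the site \emph{bad}. Follow $P_b$ to a vertex of $W$, and return to its start through one of the faces just used, crossing $ac$ and the triangle in the case of a triangle site. This gives a closed curve $\gamma_o$. Let $C_o$ be the cycle formed by $P_a$, $P_c$, a path in row $0$ and, for a triangle site, the edge $ac$. Then $\gamma_o$ crosses $C_o$ exactly once and is disjoint from $C_{o'}$ for $o'\neq o$. So the curves $\gamma_o$ are independent in $H_1(\Sigma;\mathbb Z_2)$, and at most $h$ sites are bad. Discard them.

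Associate a root with each site: the end of the witnessing path from $b$ if $ac$ is closed, and otherwise any root that makes $o$ a site. For each color $B$, keep many sites whose roots are adjacent to the same vertex $x(B)\in A\setminus B$. There are more than $k$ distinct vertices $x(B)$, since otherwise they would form a color $B$ containing $x(B)$. Keep $k+1$ colors with distinct $x(B)$.

\medskip\noindent\textbf{(iv) Ordering the arches.}
Fix a color. Among $s^2$ intervals, $s$ are pairwise disjoint or $s$ share a point. Apply this to the intervals $[\lambda,\mu]$ and then to the intervals $[\mu,\rho]$. The two families cannot both have a common point, as three segments of row $0$ and the sites with their legs would then give a large $K_{3,m}$ minor. If both families are pairwise disjoint, keep every second site. Then the intervals $[\lambda,\rho]$ are pairwise disjoint.

In the remaining case, by symmetry, we have $\lambda_1<\mu_1<\lambda_2<\mu_2<\cdots$, and all $\rho_i$ lie further right. Pass to a subsequence on which $\rho_i$ is monotone. For odd $i$, join the arches of sites $i$ and $i+1$ through row $0$ between $\rho_i$ and $\rho_{i+1}$. This gives a new arch from $\lambda_i$ to $\lambda_{i+1}$ around the leg ending at $\mu_i$. It uses an auxiliary interval of row $0$.

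Group the arches of each color into batches of $t$ consecutive ones. A batch spans one main interval and at most one auxiliary interval, and all intervals of one color are pairwise disjoint. Two families of disjoint intervals have only linearly many intersecting pairs. By thinning, we can choose one batch per color so that all their intervals are disjoint.

We now have $(k+1)t$ disjoint arches in $k+1$ consecutive blocks. Let arch $j$ end in columns $\lambda_j$ and $\rho_j$, and let its middle leg end in column $\mu_j$, where $\lambda_j<\mu_j<\rho_j<\lambda_{j+1}$. For the last arch, put $\lambda_{j+1}=\rho_j+1$. Define a model in $T$ of the grid with $t$ rows and $(k+1)t$ columns:
\begin{itemize}
\item For $i\ge2$, the branch set $(i,j)$ consists of row $i$ of the band in columns $\lambda_j,\dots,\lambda_{j+1}-1$.
\item The branch set $(2,j)$ also receives the middle leg and rows $0,1$ of column $\mu_j$.
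\item The branch set $(1,j)$ consists of arch $j$, rows $0,1$ of columns $\lambda_j$ and $\rho_j$, and row $1$ in columns $\rho_j,\dots,\lambda_{j+1}-1$.
\end{itemize}

\noindent\textbf{(v) Returning to $G$.}
We turn this into a model in $G-A$ in which each branch set $(2,j)$ contains the associated root. Of the edges of a selected triangle site, the model uses at most $ac$, and only if this side is closed. In that case, use the two witnessing paths to replace $ac$ and to connect $b$ to the root. If $ac$ is open, add the flap of the root to the branch set of $b$. For a vertex site $v$, add the flap of the root, if there is one, to the branch set of $v$. That flap has at most two neighbors, so it still realizes its edge of $T$. Roots of unused middle legs are ignored.

Add every other flap to a branch set containing two of its neighbors, if there is one. Otherwise the edges of the model among its neighbors share a vertex, because the grid has no triangle. If there are such edges, add the flap to the branch set of that vertex. Now every edge of $T$ used by the model is realized in $G-A$. With the vertices $x(B)$, we obtain an $F_{k+1,t}$ minor of $G$, a contradiction.
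\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:dec}]
Lemmas~\ref{lem:fan} and~\ref{lem:edges} give $B$ and a bounded set $Z$ settling all sites of $B$. Put $L=(A\setminus B)\cup Z$, and compute a tight core $R'$ of $(G-B)/L$. By Lemmas~\ref{lem:settled} and~\ref{lem:compare}, its skeleton has bounded genus, and (B3) embeds it.

If $*\notin R'$, undo the identification: replace $L$ by $\emptyset$ and add the new isolated vertex $*$ to $R'$. This only splits one component into components whose neighborhoods are subsets of the old one, so the genus does not grow. In either case, $(B,L,R')$ is a nice decomposition, and each piece has fewer than $2\theta$ vertices in $\beta$.

If some piece $C$ contains more than half of $Q$, return $(\emptyset,L',\{*\})$ with $L'=N_G(C)\cup(C\cap\beta)$ instead. Each component of $G-L'$ avoids $C$ or avoids $\beta$, so it contains at most half of $Q$. All sizes are bounded by a constant $d$, which may depend on $\theta$.
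\end{proof}

\subsection{Matchgates and signatures}

Following \cite{Val08,C14}, the \emph{signature} $\Sig(G,S)$ of a graph $G$ with external vertices $S$ maps each $X\subseteq S$ to $\PM(G-X)$. We also place abstract signatures on the vertices $v$ of a graph, as functions on the subsets of the set $E(v)$ of incident edges. Their values lie in the ring $\Lambda=\FF[y]/(y^{\ell+1})$. After a field extension of degree at most two, we may assume $\sqrt{-1}\in\FF$.

\begin{thm}\label{thm:network}
Fix $k,\ell,g$. Let $N$ be a connected $n$-vertex graph of maximum degree at most $3$, embedded with genus $g$. For each vertex $v$ and each $S\subseteq[k]$, let $f_{v,S}:2^{E(v)}\to\Lambda$ be given. Suppose that $f_{v,S}(X)=0$ unless $|X|\equiv\pi_v+|S|\pmod 2$, for given parities $\pi_v$. Then
\[
\sum_{p:[k]\to V(N)}\ \sum_{X\subseteq E(N)}\ \prod_{v}f_{v,p^{-1}(v)}(X\cap E(v))
\]
can be computed in time $\OO(n^{\max\{k,\omega/2\}})$.
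\end{thm}

We need a version of recursive $r$-divisions \cite{Fre} that is compatible with a spanning tree, and a version of block elimination that tolerates singular blocks.

\begin{lem}\label{lem:division}
Put $r_j=n/2^j$. In time $\OO(n\log n)$ we can compute a spanning tree $\tau$ of $N$ and partitions $\PP_0=\{V(N)\},\PP_1,\dots,\PP_s$, with $r_s=\Theta(1)$ and $|\PP_j|=\OO(n/r_j)$, such that each part of $\PP_j$
\begin{itemize}
\item has $\OO(r_j)$ vertices and is left by $\OO(\sqrt{r_j})$ edges of $N$;
\item induces a subtree of $\tau$ and is left by $\OO(1)$ edges of $\tau$;
\item is a union of $\OO(1)$ parts of $\PP_{j+1}$, if $j<s$.
\end{itemize}
\end{lem}
\begin{proof}
First we cut $\OO(\sqrt n)$ edges so that a connected planar spanning subgraph $N_0$ remains. Cut a breadth-first layering into slabs of $\lceil\sqrt n\rceil$ layers, using the cheapest offset. At most $g$ slabs are non-planar. By the tree-cotree decomposition \cite{Epp}, deleting at most $2g$ root paths of the search tree makes $N$ planar. Cut the edges at the vertices of these paths in the non-planar slabs. Finally, restore edges between different components until the graph is connected.

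Next, let $U$ be connected in $N_0$, with vertex weights that are each at most $1/10$ of the total. In linear time we can split $U$ into two connected sets, each with at least $1/4$ of the weight, by cutting $\OO(\sqrt{|U|})$ edges. Indeed, if no bridge does this, then all bridges point to one bridgeless component when directed to their heavier side. Move the weight behind each bridge leaving this component to its end in the component. The component is not a single vertex, since $3/4+1/10<1$. So it is $2$-connected, and each of its vertices has less than $1/4+1/10$ of the weight. Miller's theorem \cite{Mil} gives a simple cycle of length $\OO(\sqrt{|U|})$ in its dual, whose faces have size at most $3$, with at most $2/3$ of the weight on each side. This cycle is a cut with two connected sides.

At each split, we mark one of the newly cut edges. Let $C$ be a large constant. On level $j$, give each vertex $v$ the weight
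\[
\frac1{r_j}+\frac{\#\{\text{cut edges at }v\}}{C\sqrt{r_j}}+\frac{\#\{\text{marked edges at }v\}}{C}.
\]
As long as $r_j\ge10$, obtain $\PP_j$ from $\PP_{j-1}$ by splitting parts while their weight exceeds $2$. By induction, all parts have weight in $[1/2,2]$. Passing to the next level at most doubles the weights, and a split adds weight $\OO(1/C)$. So three rounds of splits suffice on each level.

To count the parts, let $q_j=|\PP_j|/2^j$ and $q=\max_jq_j$. The number of edges cut up to level $j$ is $\OO(\sum_{i\le j}|\PP_i|\sqrt{r_i})=\OO(q2^j\sqrt{r_j})$, with a constant independent of $C$. Summing all weights on level $j$ gives $q_j/2\le1+\OO(q/C)$. Hence $q\le4$ for large $C$.

The tree $\tau$ consists of the marked edges and spanning trees of the last parts. The bounds on each part follow because its weight is at most $2$.
\end{proof}

\begin{lem}\label{lem:elim}
Let $M$ be a skew-symmetric $m\times m$ matrix over $\Lambda$, indexed by a list $I$ of even length followed by a list $\partial$. In time $\OO(m^\omega)$ we can find $\kappa\in\Lambda$ and a skew-symmetric matrix $M'$ indexed by $I'$ and $\partial$, where $|I'|\le|\partial|+2\ell$ is even, with the following property. If both matrices are extended by the same rows and columns, with zero entries at $I$ and $I'$, then the Pfaffian of the first extension is $\kappa$ times that of the second.
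\end{lem}
\begin{proof}
Row bases, inverses and determinants over $\FF$ take time $\OO(m^\omega)$ \cite{IMH}. For a matrix that is invertible modulo $y$, the same holds for its inverse and determinant over $\Lambda$, using the pivots found modulo $y$.

Let $J$ be a row basis of $M[I]$ modulo $y$. By skew-symmetry, $M[J]$ is invertible and $|J|$ is even. Move $J$ to the front, record the sign, and apply
\[
\Pf\begin{pmatrix}P&Q\\-Q^{\mathsf T}&S\end{pmatrix}=\Pf(P)\,\Pf(S+Q^{\mathsf T}P^{-1}Q)
\]
with $P=M[J]$. This does not affect the added rows and columns. The remaining block on $I'=I\setminus J$ vanishes modulo $y$. If $|I'|>|\partial|+2\ell$, then every term of an extended Pfaffian that avoids the prescribed zeros has more than $\ell$ factors from this block. In that case, return $\kappa=0$ and $I'=\emptyset$.

It remains to compute $\Pf(P)$. It is the unique square root of $\det P$ with the correct residue modulo $y$, so it suffices to work over $\FF$. Split the indices of $P$ into halves. Eliminate a maximal invertible principal block of the first half, computing its Pfaffian recursively. The remaining indices $X$ of this half span a zero block. Since $P$ is invertible, there is a set $X'$ in the second half such that the current $X\times X'$ block is invertible. The Pfaffian on $X\cup X'$ is the determinant of this block, up to an explicit sign. Eliminate $X\cup X'$ and recurse on the rest. Two recursive calls of half the size give total time $\OO(m^\omega)$.
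\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:network}]
We may assume that $k+\sum_v\pi_v$ is even, as the sum is zero otherwise. Apply Lemma~\ref{lem:division}.

Fix $p$, and call $v$ \emph{odd} if $\pi_v+|p^{-1}(v)|$ is odd. \emph{Flip} each edge of $\tau$ that has an odd number of odd vertices on either side, by exchanging the roles of ``in $X$'' and ``not in $X$'' at both ends. This preserves the inner sum. Afterwards, every signature vanishes on sets of odd size.

We realize each such signature by a prism with triangles $abc$ and $a'b'c'$, external vertices $a,b,c$, and edges $aa',bb',cc'$ of weight $1$. Give the edges of $a'b'c'$ opposite to $a',b',c'$ the weights $u_a,u_b,u_c$, and the corresponding edges of $abc$ the weights $w_a,w_b,w_c$. The values of the signature on $\emptyset,bc,ac,ab$ are
\[
1+u_aw_a+u_bw_b+u_cw_c,\qquad u_a,\qquad u_b,\qquad u_c.
\]
This realizes every quadruple with an entry equal to $1$. Among four elements of $\Lambda$, one divides the others, so every quadruple is realized up to a scalar $\kappa_v$. At vertices of degree less than $3$, extend the signature by zeros. Call $\kappa_v$ and the weights the \emph{data} of $v$.

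Replacing all vertices by prisms gives a graph $\hat N$ of genus at most $g$ that does not depend on $p$. The inner sum equals $\PM(\hat N)\prod_v\kappa_v$. By \cite{GL,Tes}, $\PM(\hat N)$ is a linear combination of $\OO(1)$ Pfaffians, whose entries are the edge weights times fixed fourth roots of unity. This is a polynomial identity over $\mathbb Z[\frac12,\sqrt{-1}]$. For fixed $g$, Tesler's construction takes linear time: it cuts the surface open, orients the plane part by Kasteleyn's rule, and orients the cut edges by parity counts along the boundary. The perfect matching of all edges $aa',bb',cc'$ determines the global sign. So it suffices to sum one such Pfaffian, times $\prod_v\kappa_v$, over all $p$.

Given $U\subseteq V(N)$ and its data, let $\partial$ consist of the prisms of the vertices of $U$ that have a neighbor outside $U$. Let $I$ consist of the other prisms of $U$. A \emph{summary} of $U$ is a pair $(\kappa,M')$ as in Lemma~\ref{lem:elim} for the block of $U$, with $\prod_{v\in U}\kappa_v$ included in $\kappa$. Prisms and the lists $I'$ have even length, so reordering them causes no signs. Summaries of $\OO(1)$ disjoint sets, each left by $\OO(\sqrt r)$ edges, can be merged in time $\OO(r^{\omega/2})$: insert the entries for the edges between the sets and apply Lemma~\ref{lem:elim}.

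Suppose that a part $U\in\PP_j$ contains no vertex $p(i)$. Since $U$ induces a subtree of $\tau$, its data depend only on which edge of $\tau$ leads from $U$ towards each $p(i)$. This leaves $\OO(1)$ possibilities. We compute summaries for all parts and all possibilities bottom-up, in time $\OO(\sum_j(n/r_j)r_j^{\omega/2})=\OO(n^{\omega/2})$. For $k=0$, this completes the proof.

For $k\ge1$, consider a tuple $(U_1,\dots,U_k)\in\PP_j^k$. All maps with $p(i)\in U_i$ for every $i$ give the same data outside $\bigcup_iU_i$, again because the parts are subtrees. We compute a summary of this complement for every tuple, top-down. For a tuple on level $j+1$, merge the summary of its parent tuple with $\OO(1)$ summaries of parts of $\PP_{j+1}$. The required directions in $\tau$ are found in constant time from a depth-first numbering. On the last level, each tuple covers $\OO(1)$ maps $p$, and each needs a Pfaffian of constant size. The total time is
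\[
\OO\Bigl(\sum_j(n/r_j)^k\,r_j^{\omega/2}\Bigr).
\]
Since $1<\omega/2<2$, this geometric sum is $\OO(n^{\omega/2})$ for $k=1$, and $\OO(n^k)$ for $k\ge2$.
\end{proof}

\section{Proof of Theorem 1}\label{sec:main}

Put $e=\max\{k,\omega/2\}$. For a piece $C$ of a nice decomposition, let $G_C$ consist of $C\cup N_G(C)$ and the edges incident with $C$.

\begin{lem}\label{lem:step}
Given a $(k,d)$-nice decomposition $(B,L,R)$ of a graph $G$ with $\OO(n)$ edges, and $\Sig(G_C,N_G(C))$ for all pieces $C$, we can compute $\PM(G)$ in time $\OO(n^e)$.
\end{lem}
\begin{proof}
Let $U=(R\setminus\{*\})\cup L\cup B$. The \emph{trace} of a piece is its neighborhood in $(G-B)/L$. The trace of an edge of $G[U]$ is the image in $R$ of its ends outside $B$. For each trace $K$, let $G_K$ be the union of the graphs $G_C$ and the edges with that trace.

For $X\subseteq(K\setminus\{*\})\cup L\cup B$, let $F_K(X)$ be the total weight of the matchings in $G_K$ that cover exactly $X$ and the pieces with trace $K$. These tables have constant size and are obtained by one convolution per piece or edge. Now $\PM(G)$ is the sum of $\prod_KF_K(X_K)$ over all partitions of $U$ into sets $X_K$.

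Let $N$ be the incidence graph between $R$ and the traces. It has genus at most $d$, as it differs from the skeleton only by subdivisions, parallel paths and vertices of degree at most $1$. For $D\subseteq L$, define signatures over $\Lambda$ with $\ell=|L|$, indexed by sets $S\subseteq B$:
\begin{itemize}
\item A vertex of $R\setminus\{*\}$ requires exactly one of its edges. The vertex $*$ requires a number of edges congruent to $|L|$ modulo $2$. At these vertices, the signatures for $S\neq\emptyset$ are zero.
\item At a trace $K$, let $X\subseteq K\setminus\{*\}$ and $\epsilon\in\{0,1\}$ describe the chosen edges, where $\epsilon$ refers to the edge to $*$ and is $0$ if $*\notin K$. The value is
\[
\sum_{L'\subseteq D,\ |L'|\equiv\epsilon\ (\mathrm{mod}\ 2)}y^{|L'|}\,F_K(X\cup S\cup L').
\]
\end{itemize}
These signatures satisfy the parity condition of Theorem~\ref{thm:network}, because a matching covers an even number of vertices.

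To reduce degrees, repeatedly split a vertex requiring exactly one edge into a path of three such vertices, distributing its edges among the two ends. Split $*$ into a path of parity constraints. Both operations can follow the embedding and preserve the sum. Connect different components by subdivided edges whose middle vertex forbids both halves. Theorem~\ref{thm:network} now computes the sum $\Phi_D\in\Lambda$ in time $\OO(n^e)$.

The coefficient of $y^{|L|}$ in $\Phi_D$ is the sum of $\prod_KF_K(X_K)$ over all families that use each vertex of $U\setminus L$ once, avoid $L\setminus D$, and use vertices of $D$ a total of $|L|$ times. By inclusion-exclusion, the coefficient of $y^{|L|}$ in $\sum_{D\subseteq L}(-1)^{|L\setminus D|}\Phi_D$ retains the families that use every vertex of $L$, and thus use each exactly once. This coefficient is $\PM(G)$.
\end{proof}

We now compute $\Sig(G,S)$ recursively, for $G\in\GG$ and sets $S$ of constant size, starting with $S=\emptyset$. Call $V(G)\setminus S$ the \emph{interior}. If it is empty, use brute force. Otherwise:
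\begin{enumerate}
\item Apply Theorem~\ref{thm:dec}, with $Q=V(G)\setminus S$ at even depth and $Q=S$ at odd depth.
\item For each piece $C$, recursively compute $\Sig(G_C,N_G(C)\cup(S\cap C))$. Note that $G_C\in\GG$.
\item For each $X\subseteq S$, attach a pendant edge of weight $1$ to every vertex of $X$. The new graph has value $\PM(G-X)$. Each new vertex joins an existing piece or forms a piece with at most one neighbor. So the decomposition stays nice, the signatures of its pieces are known, and Lemma~\ref{lem:step} applies.
\end{enumerate}
Let $b=k+d+3$. A step at even depth raises $|S|$ by at most $b$, and a step at odd depth leaves at most $|S|/2+b$ external vertices. Hence $|S|\le4b$ throughout.

A call with $m\ge1$ interior vertices takes time $\OO(m^e)$, including its children with empty interior. At depths $2j$ and $2j+1$, the interiors have size at most $n/2^j$, and at each depth they are disjoint. Since $e>1$, the total time is $\OO(\sum_jn(n/2^j)^{e-1})=\OO(n^e)$. \qed

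\section{Proof of Theorem 2}\label{sec:lower}

We use the planar crossover matchgate with weights $\pm1$ from \cite{CG}. Replacing every crossing of a drawing by this gadget multiplies the weight of each perfect matching by $-1$ for every crossing between two of its edges. This remains true if further vertices and edges, which are not drawn, are attached to the original vertices. An edge of integer weight $w\ge0$ can be replaced by $w$ parallel unweighted paths of length $3$.

\medskip\noindent\textbf{(a)} Take a CNF formula with $m$ variables and $q=m^{\OO(1)}$ clauses. We may assume that $k$ divides $m$ and that $\varepsilon<1$. Divide the variables into $k$ groups, each with $N=2^{m/k}$ assignments.

For group $i$, take a path on $2N-1$ vertices. Its odd-numbered vertices, the \emph{stops}, represent the assignments of the group. Add an undrawn vertex $x_i$ adjacent to these stops. In a perfect matching, $x_i$ selects one stop, and the rest of the path is then matched uniquely. Draw the $k$ paths one after another on a horizontal line.

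For each clause, take two vertices joined by parallel edges: one of weight $2^k$, and an edge $e_S$ of weight $-1$ for every $S\subseteq[k]$. Draw all these edges as horizontal lanes above the entire line. Let $e_S$ dip below each stop whose group belongs to $S$ and whose assignment satisfies the clause. A dip crosses each path edge at that stop once. The dips can be drawn with $N\cdot m^{\OO(1)}$ crossings in total, so that any two lanes cross an even number of times. Multiply the weight of $e_S$ by $-1$ for each of its dips, and replace all crossings by gadgets. The resulting graph is $k$-apex.

Fix the selected stops. For a clause, put $s_i=-1$ if the assignment selected in group $i$ satisfies it, and $s_i=1$ otherwise. A dip crosses exactly one matched path edge, unless its stop is selected, in which case it crosses none. So $e_S$ contributes $-\prod_{i\in S}s_i$, and the clause contributes
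\[
2^k-\prod_{i=1}^k(1+s_i).
\]
This is $2^k$ if the clause is satisfied and $0$ otherwise. Hence the value of the graph is $2^{kq}$ times the number of satisfying assignments.

That number is at most $2^m$. So it is non-zero if and only if it is non-zero modulo one of the first $m$ odd primes $p$, which have size $\OO(m\log m)$. For each such $p$, reduce the weights modulo $p$ and replace them by parallel paths. This gives an unweighted $k$-apex graph with $N\le n\le N\cdot m^{\OO(1)}$, and $p\le(\log n)^2$ for large $m$. An $\OO(n^{k-\varepsilon})$ time algorithm would decide satisfiability in time $2^{(1-\varepsilon/k)m}m^{\OO(1)}$, contrary to SETH.

\medskip\noindent\textbf{(b)} Under ETH, there are $\delta_0>0$ and graphs $H_s$ with $s$ vertices and maximum degree $3$ such that colorful copies of $H_s$ in vertex-colored $N$-vertex graphs cannot be detected in time $\OO(N^{\delta_0s/\log s})$. This is due to Marx \cite{Marx10}; see \cite[Theorem 1.1]{CDNW} for this formulation.

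Write such an instance as a constraint system with one variable per vertex-edge incidence of $H_s$, an equality constraint per vertex, and an adjacency constraint per edge. Take two copies, and pad corresponding constraints with shared single-valued variables. We obtain $r\le5s$ ternary constraints, each with at most $N^2$ allowed triples, and every variable occurs in exactly two distinct constraints.

Let $u$ be a constraint on variables $z_1,z_2,z_3$. For each allowed triple $(a_1,a_2,a_3)$, place four consecutive points on a line, with the following labels and multipliers, where $y$ is an indeterminate:
\[
\begin{array}{l|cccc}
\text{point}&w'&p&w&q\\\hline
\text{label}&(z_2,a_2)&(z_1,a_1)&(z_2,a_2)&(z_3,a_3)\\
\text{multiplier}&-1&y&1&1
\end{array}
\]
Keep the points of each constraint consecutive. Join any two equally labeled points of different constraints by a semicircle below the line, weighted by the product of their multipliers. Replace all crossings by gadgets. Attach a pendant terminal to every point, above the line. For each triple, join the terminals of $p$ and $q$ by a \emph{cover edge}. For each constraint $u$, add a vertex $x_u$ adjacent to the terminals of all its points $w$ and $w'$.

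In a perfect matching, every $x_u$ selects a triple. A point is matched by a semicircle exactly if its terminal is matched by a cover edge or to some $x_u$. Exchanging the roles of $w$ and $w'$ in a selected triple negates the multiplier. It changes the parity of the number of crossings exactly if $p$ is matched by a semicircle, that is, if the cover edge of the triple is used. So the matchings in which some selected cover edge is unused cancel in pairs.

The remaining matchings have degree at least $r$ in $y$, with equality if only the selected cover edges are used. In that case, exactly two points of each variable must be matched by semicircles, which is possible if and only if their values agree. The crossing pattern of these semicircles does not depend on the values. Thus the coefficient of $y^r$ is $\pm2^r$ times the number of solutions.

All weights other than $1$ lie in the plane part of the graph. Replace $-1$ by a second indeterminate, evaluate at polynomially many pairs of positive integers using parallel paths, and interpolate. By Fact~\ref{fact:fan}(a), every queried graph is a minor of some $F_{r,t}$. The number and size of the queries are $N^{\OO(1)}$, with an exponent independent of $r$.

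A class of fan number $k$ contains all these graphs for $s=\lfloor k/5\rfloor$. An $\OO(n^\eta)$ time algorithm for the class therefore detects colorful copies of $H_s$ in time $N^{\OO(\eta+1)}$. This forces $\eta=\Omega(k/\log k)$ for large $k$. For the remaining $k$, choose $\delta$ so small that $\delta k/\log k<1$, which does not suffice to read the input. \qed

\section{Conclusions and future work}

Under ETH, the exponent of counting perfect matchings in a minor-closed class of finite fan number $k\ge2$ lies between $\Omega(k/\log k)$ and $k$. Under SETH, it equals $k$ whenever the class contains all $k$-apex graphs.

We have not determined the exact exponent of every class. In particular, it remains open for the minors of the graphs $F_{k,t}$ themselves. The logarithmic gap enters only through the lower bound for colorful subgraphs. If Marx's conjecture that treewidth cannot be beaten \cite{Marx10} holds for patterns of maximum degree $3$, then our reduction shows that the exponent is $\Theta(k)$ for every such class.

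\end{document}
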